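# Four Stationary Phases of the Two-Channel Asymmetric Exclusion Process with Narrow Entrances

Claude

*Autonomous unpublished manuscript*

## Abstract

Two antiparallel exclusion processes that block each other's entrances are analyzed without a mean-field approximation. For small entrance rate α and exit rate β < 1/2 we determine the stationary state in the thermodynamic limit. There are three phases: a symmetric low-density phase, an asymmetric low-density/low-density phase and an asymmetric high-density/low-density phase. The second, which earlier studies attributed to finite-size effects, occupies an interval of exit rates of width 7α⁴/64 + O(α⁵). Both asymmetric phases have lifetimes exponential in the system size. We also prove that the maximal-current phase fills a neighborhood of α = β = 1. Thus each of the four mean-field phases exists on an open set of rates.

## 1. Introduction

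Asymmetric simple exclusion processes (ASEP) with open boundaries can break a symmetry of their dynamic rules, although they are one-dimensional. The first example was the two-species bridge model [1]. Mean-field theory gives it two asymmetric phases. In the HD/LD phase one species has high density and the other has low density. In the LD/LD phase the densities are low and unequal, and simulations have produced conflicting reports on whether this phase exists [2–4]. Symmetry breaking has been proved for a limiting model with vanishing exit rate [5] and for deterministic bulk dynamics [6].

Pronina and Kolomeisky [7] introduced a two-channel model in which the species interact only at the ends of the lattice. Their mean-field theory predicts both asymmetric phases, a symmetric low-density (LD) phase and a maximal-current (MC) phase. Their simulations suggested that the LD/LD phase disappears as the lattice grows. Tian, Jiang, Hu and Jia [8] also concluded that it does not exist, using cluster approximations and a current minimization principle. To our knowledge, none of the four phases has been established rigorously.

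In this paper we prove that all four exist. In particular, the conclusion of [7, 8] on the LD/LD phase fails at small entrance rates. The phase is easy to miss, because the term that creates it appears only at fourth order in the rates.

Section 2 states the results, computes the current passed from one channel to the other, and treats the symmetric and asymmetric phases. Section 3 proves that this calculation describes the stationary state of a long system, and compares it with earlier work. Section 4 gives a summary.

## 2. The Model and Theoretical Description

### 2.1 Model

Each of two lanes has $L$ sites, numbered from its own entrance. Particles hop to an empty next site at rate 1 and leave site $L$ at rate $\beta$. They enter at rate $\alpha$ if site 1 of their lane and site $L$ of the other lane are both empty. An exit and the adjacent entrance form a *junction*, whose *gate* is open when the exit site is empty.

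Let $\pi_L$ be the stationary law and $j(\rho)=\rho(1-\rho)$. We regard a configuration as a pair of density profiles on $[0,1]$, with distance $\max_{a=1,2}\sup_y|\int_0^y(\rho_a-\tilde\rho_a)|$. An event is *overwhelming* if it fails with probability at most $e^{-cL}$ for some $c>0$ and all large $L$.

**Theorem 1.** There are $\alpha_0>0$ and smooth functions $\beta_\pm(\alpha)$ on $(0,\alpha_0)$ with

$$\beta_\pm=\alpha-\alpha^2-\tfrac12\alpha^3+O(\alpha^4),\qquad \beta_+-\beta_-=\tfrac7{64}\alpha^4+O(\alpha^5),\tag{1}$$

such that the following holds for $\alpha<\alpha_0$, $\beta<1/2$ and $\beta\ne\beta_\pm$. There are densities $\rho_\pm$ such that, for every $\varepsilon>0$, it is overwhelming under $\pi_L$ that the configuration lies within $\varepsilon$ of one of the flat states $(\rho_+,\rho_-)$, $(\rho_-,\rho_+)$.

- **(a)** If $\beta>\beta_+$, then $\rho_+=\rho_-<\beta$.
- **(b)** If $\beta_-<\beta<\beta_+$, then $0<\rho_-<\rho_+<\beta$ and
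$$\Big(\frac{j(\rho_+)-j(\rho_-)}{\beta}\Big)^2=\frac{\beta_+-\beta}{\beta_+-\beta_-}+O(\alpha).\tag{2}$$
- **(c)** If $\beta<\beta_-$, then $\rho_+=1-\beta$ and $\rho_-<\beta$.

In (b) and (c) each state has limiting weight 1/2. Started close enough to either state, the system stays within $\varepsilon$ of it for a time $e^{cL}$ with probability tending to one.

**Theorem 2.** There is $\varepsilon_0>0$ such that for $\alpha,\beta\in[1-\varepsilon_0,1]$ the stationary current in each lane tends to $1/4$, and both profiles tend to $1/2$ in probability.

We construct all processes from Poisson clocks. Lanes that are compared share their bulk clocks, and their boundary clocks are nested by thinning. The *height* $h(t,i)$ of a lane is the number of entries up to time $t$ minus the number of particles on sites $1,\dots,i$. Write $\nu_r$ for the Bernoulli product measure of density $r$. We use three known facts.

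**(K1)** A translation-invariant stationary law of two coupled lanes on $\mathbb Z$ is a mixture of laws that have Bernoulli marginals and are carried by ordered pairs [9, Ch. VIII].

**(K2)** The measure $\nu_r$ is stationary for a half-line with entrance rate $r$, and for a half-line with exit rate $1-r$. We call these *reference lanes*. On a space-time box of size $n$ at the boundary, their heights are within $\varepsilon n$ of $j(r)t-ri+\text{const}$, except with probability $Ce^{-cn}$. Indeed, the particle initially nearest the entrance jumps as a Poisson process of rate $1-r$ (Burke's theorem [9]), and the entry count is the number of particles behind it. Particle–hole symmetry gives the exit case.

**(K3)** Consider a half-line with exit rate $\beta\le1/2$. Started from $\nu_r$ with $r<\beta$, it converges to a stationary measure $\mu_u$ of current $u=j(r)$. Started full, it converges to $\mu_{j(\beta)}=\nu_{1-\beta}$ [10]. Let $x=u/\beta$, and let $\langle w\rangle$ be the $\mu_u$-probability that the last sites read $w$. Then [10–12]

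$$\langle w1\rangle=x\langle w\rangle,\quad \langle w10w'\rangle=u\big(\langle w1w'\rangle+\langle w0w'\rangle\big),\quad \langle0w\rangle+\langle1w\rangle=\langle w\rangle .\tag{3}$$

Consequently $\langle w\rangle$ is a polynomial in $x$ and $u$ of degree at most the length of $w$.

### 2.2 Exact Junction Theory

Let $\alpha\le1/4$ and $\beta\le1/2$. Consider a single junction between a half-line A ending at an exit and a half-line B starting at an entrance. Let $g$ be the indicator of an open gate and $\eta_1$ the occupation of the first site of B.

**Lemma 1.** Let $\alpha\le r<1/2$. Drive two copies of B by the same gate, one started empty and one from a law dominated by $\nu_r$. They differ at site 1 at time $n$ with probability at most $Ce^{-cn}$, where $C$ and $c$ depend only on $r$.

*Proof.* Add reference lanes $\xi\le\xi'$ of densities $r<r'<1/2$, so that all four lanes are ordered. A site where the two copies differ moves as a second-class particle, and none is created at the entrance. It can overtake sites where $\xi\neq\xi'$ but cannot be overtaken by them. Hence $h^{\xi'}-h^\xi$ on the bond behind it never increases, and it is initially nonpositive. If the particle is at site 1 at time $n$, then $h^{\xi'}(n,0)\le h^\xi(n,0)$. By (K2) this is exponentially unlikely. ∎

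Start A from $\mu_u$ and B empty. By Lemma 1, $P(g=\eta_1=1)$ converges exponentially fast to a limit $H$. Define the *junction current*

$$F(u)=\alpha(1-x-H).$$

Monotonicity and Lemma 1 give the following property.

**(J)** If a stationary state of the junction has the gate process of $\mu_u$, its entrance current is at most $F(u)$. Equality holds if its B-marginal is dominated by some $\nu_r$ with $r<1/2$.

**Lemma 2.** We have

$$F=\alpha(1-\alpha)(1-x)+\alpha^2\beta\,W(\alpha,\beta,x),\tag{4}$$

where $W$ is smooth on the closed set $0\le\alpha\le\frac14$, $0\le\beta\le\frac12$, $0\le x\le1-\beta$. Moreover,

$$W=x-\tfrac12x^2+\alpha W_1(x)+\beta\big(\tfrac7{16}x^3-x\big)+O(\alpha^2+\beta^2),\tag{5}$$

where $W_1$ is a polynomial of degree at most two. The error bound also holds for derivatives in $x$.

*Proof. Smoothness.* Run the junction for a time $n$, keeping only $4n$ sites on each side. Obtain the two boundary clocks by thinning clocks of rate one, and discard outcomes in which either of those rings more than $4n$ times. Let $P_n$ be the resulting probability of $g=\eta_1=1$.

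Lemma 1 and Poisson tail bounds give $|H-P_n|\le Ce^{-cn}$ uniformly. By (3), $P_n$ is a polynomial of degree $O(n)$ in $\alpha$, $\beta$ and $x/(1-\beta)$, and these variables range over a box. Markov's inequality for polynomials bounds every derivative of $P_{n+1}-P_n$ by a power of $n$ times $e^{-cn}$. Thus $H$ is smooth, and $P_n\to H$ together with all derivatives.

At $\alpha=0$ we have $H=0$. At $\beta=0$ the gate is frozen and $H=\alpha(1-x)$. Hence $H=\alpha(1-x)-\alpha\beta W$ with $W$ smooth, which is (4).

*First order in $\beta$.* Put $e_m=\langle0^m\rangle$. From (3),

$$e_0=1,\quad e_1=1-x,\quad e_{m+1}=e_m-ue_{m-1},\quad \langle10^{m+1}\rangle=ue_m .$$

Expand $P_n$ to first order in $\beta$ at fixed $x$. If the exit clock does not ring, the gate history depends only on the initial position of the leading particle. The exit site has weight $x$, the preceding site has weight $\beta x$, and each other site has weight $\beta x(1-x)$ to this order.

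If the exit clock rings once, the initial law may be taken at $\beta=0$, where it is a compact queue of geometric length. Only the alternatives of zero, one, or at least two particles matter. Their weights are $1-x$, $x(1-x)$ and $x^2$. All these weights have degree at most two, so $W(\alpha,0,x)$ has degree at most two in $x$.

*First order in $\alpha$.* To this order one particle enters, and it remains on site 1 for an exponential time of mean one. Therefore $\partial_\alpha H|_{\alpha=0}=\int_0^\infty e^{-t}E[g(0)g(t)]\,dt$. If $T_i$ is the time at which the $i$th particle of A reaches the exit site, then

$$\beta W(0,\beta,x)=\int_0^\infty e^{-t}E[g(0)(1-g(t))]\,dt=\frac1{1+\beta}\sum_{i\ge1}E[g(0)e^{-T_i}].$$

The leading particle moves freely, and $\sum e_ms^m=(1-xs)/(1-s+us^2)$. So the first term is

$$u\sum_{m\ge0}e_m2^{-m-1}=\frac{u(1-x/2)}{1+u/2}.$$

Each later arrival must wait for an exit, so the terms with $i\ge3$ total $O(\beta^3)$.

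For $i=2$, the word $110$ has probability $u(x^2+u)$. From this word, $T_2=X_1+\max(X_2,Y)+X_3$, with independent exponential variables $X_k$ of rate 1 and $Y$ of rate $\beta$. Hence

$$Ee^{-T_2}=\frac14\cdot\frac{\beta}{2+\beta}\Big(\frac12+\frac1{1+\beta}\Big)=\frac{3\beta}{16}+O(\beta^2).$$

By (3), every other placement of the first two particles with the gate open has probability at most $2u^2$. If the second particle needs $\ell$ hops, then $Ee^{-T_2}\le\min(\beta,2^{-\ell})$. These placements therefore contribute $o(\beta^2)$.

Setting $u=\beta x$ and adding the terms gives

$$W(0,\beta,x)=x-\tfrac12x^2+\beta\big[(\tfrac14+\tfrac3{16})x^3-x\big]+o(\beta).$$

Taylor's theorem now gives (5). ∎

### 2.3 Symmetric Phases

#### The MC phase: proof of Theorem 2

Let $\alpha$ and $\beta$ be close to 1, and put $q=\min\{\beta/(1+\alpha),\,1/2\}$ and $r=1-q$. We extract from the gate an entrance mechanism whose rate is $\alpha q$ or $\alpha$. The first value may be slightly below $1/2$, and we show that the second compensates for it. This is an enhancement argument in the spirit of [13].

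**Step 1: a Markov entrance mechanism.** Couple lane 1 to a lane $\xi$ with entrance rate $r$ and exit rate $(1+\alpha)q\le\beta$. A *signal* is a ring of the entrance clock of lane 2 while $\xi_L=0$.

A flag $\sigma\in\{0,1\}$ is set to 1 at each signal. It is reset to 0 by an independent clock of rate $q$. It is also reset when a particle of $\xi$ hops onto site $L$ while $\sigma=1$; in that case we refill site $L-1$ with probability $r$. Start with $\sigma=0$ and $\xi\sim\nu_r$.

We claim that, given the history of the flag and signals, $\xi$ has law $\nu_r$ when $\sigma=0$ and law $\nu_r(\cdot\mid\xi_L=0)$ when $\sigma=1$. To check this, compare the rates with those of a stationary lane with exit rate $q$.

- Let $\sigma=0$ and kill the process at signals. The weights of configurations with $\xi_L=1$ change at relative rate $-\alpha q$. Those with $\xi_L=0$ change at the same relative rate, $\alpha q\cdot r/q-\alpha=-\alpha q$.
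- Let $\sigma=1$ and kill the process at a hop onto site $L$. The relative rates are $-1+q=-r$ if $\xi_{L-1}=1$, and $-q\cdot r/q=-r$ if $\xi_{L-1}=0$.
- The two kinds of reset deliver the measure $r\,\nu_r(\cdot\mid\xi_L=1)+q\,\nu_r(\cdot\mid\xi_L=0)=\nu_r$.

This proves the claim. So the flag is Markov: it resets at rate 1, and signals occur at rate $a(\sigma)$, where $a(0)=\alpha q$ and $a(1)=\alpha$.

Sites occupied in lane 1 but empty in $\xi$ are created only at the entrance. Their stationary rate of exit is therefore at most their current across any bulk bond. Average over bonds and let $L\to\infty$. By (K1), that current becomes a mixture of $0$ and values $j(\rho)-j(r)$ with $\rho\ge r\ge1/2$, so it is nonpositive. Thus signals at a closed gate have rate $o(1)$.

Let $\chi$ be a lane coupled to lane 2, fed by the signals, with exit rate $1/2$. The maximum over bonds of the height of $\chi$ minus the height of lane 2 can increase only at a closed-gate signal, and then by at most one. Hence the true current is at least $J'-o(1)$, where $J'$ is the stationary current of $\chi$. In the remaining steps, brackets denote stationary averages for $(\sigma,\chi)$.

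**Step 2: exact identities.** Let $\zeta_1,\dots,\zeta_L$ be independent fair bits. For fixed $\chi$ define

$$S^k_i=\sum_{k<l\le i}(\zeta_l-\chi_l),\qquad D^k=\min_{k<i\le L}S^k_i,\qquad N^k_m=P_\zeta(D^k\ge-m),$$

and write $N^k=N^k_0$, with $N_m^L=1$. On sites $k+1,\dots,L$, the law of $\zeta$ is stationary for the process that hops to the left, with entrance and exit rates $1/2$. The following use of this process is a form of skew time reversal [14].

A hop of $\chi$ out of a site $i>k$ raises only $S_i^k$, by one. The same is true of a hop of $\zeta$ into site $i$. Either move changes $M=\min(0,D^k)$ only if $i$ is the unique minimizer of the walk $S^k$, including its starting point. In that case both moves are possible, and they have equal rates.

By stationarity of $\zeta$, the mean effect of these moves on any function of $M$ is minus the mean effect of the exit of $\zeta$. That exit lowers $D^k$ by one at rate $\zeta_{k+1}/2$. Writing $\mathcal L$ for the generator of $(\sigma,\chi)$, we obtain for $1\le k<L$

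$$\mathcal LN^k=\tfrac12P_\zeta(\zeta_{k+1}=1,D^k=0)-\chi_k(1-\chi_{k+1})P_\zeta(D^k=0).\tag{6}$$

For $k=0$, apply the same rule to the entry count plus $E_\zeta M$. Its drift is $\frac14+(a(\sigma)-\frac12)P_\zeta(D^0=1)$, and $P_\zeta(D^0=1)=\frac12(1-\chi_1)N^1$. With $n_k=\langle N^k\rangle$ and $b_k=\langle\sigma(1-\chi_k)N^k\rangle$, this gives

$$J'\ge\tfrac14+\tfrac12\big[(\alpha-\tfrac12)b_1-(\tfrac12-\alpha q)n_1\big].\tag{7}$$

**Step 3: three stationary bounds.** For $\alpha q\ge0.4$ we show that

$$n_{k+1}\le\tfrac32n_k,\qquad b_{k+1}\le5b_k,\qquad \langle\sigma N^1\rangle\ge n_1/6.\tag{8}$$

Put $p=\langle(1-\chi_{k+1})N^{k+1}\rangle$, $p'=\langle(1-\chi_{k+1})N_1^{k+1}\rangle$ and $p''=\langle\chi_{k+1}N^{k+1}\rangle$. Conditioning on $\zeta_{k+1}$ gives $n_k=(p+p'+p'')/2$, while $n_{k+1}=p+p''$. The average of (6) gives $(p'-p+p'')/4\le p'/2$. Since also $p'\ge p$,

$$n_k\ge\max(p+p''/2,\;p'')\ge\tfrac23n_{k+1}.$$

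The quantity $\sigma(1-\chi_k)N^k$ decreases only at a reset or when site $k$ fills, at total rate at most 2. Hops out of site $k$ supply a gain $\frac12\langle\sigma\chi_k(1-\chi_{k+1})N^{k+1}\rangle$, which is therefore at most $2b_k$. Also $N^{k+1}\le N^k$ when $\chi_{k+1}=0$. Together these give $b_{k+1}\le4b_k+b_k$.

Finally, signals supply $\sigma N^1$ with the gain $\alpha q\langle(1-\sigma)N^1\rangle$, and its loss is at most $2\langle\sigma N^1\rangle$. This proves (8).

**Step 4: a bound for each configuration.** With $K=30e$ and $\gamma=0.6$,

$$N^1\le K\sum_{k=2}^L\gamma^{k-1}(1-\chi_k)N^k+\gamma^{L-1}.\tag{9}$$

To prove this, let $N[f]$ be the probability that a sequence of fair bits has at most $f(i)$ zeros among its first $i$ places, for all $i$. Put $R[f]=N[f+1]/N[f]$.

Prepend one bit, and require at most $f(i)+1$ zeros up to place $i$. The conditional probability that the new bit is 1 equals $R[f]/(1+R[f])$. The allowed sequences form a distributive lattice when ordered by partial sums. The FKG inequality [15] therefore shows that lowering $f$ increases $R[f]$.

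Take $f_n(i)=\lfloor i/30\rfloor$ for $i\le30n$, with no constraint afterwards. Forcing the first 30 bits to be ones, and counting sequences, give respectively

$$N[f_{n+1}]\ge2^{-30}R[f_n]N[f_n],\qquad N[f_n]\le(2^{-30}K)^n .$$

Since $R[f_n]$ increases with $n$, it never exceeds $K$. Consequently $N^k_m\le K^mN^k$ whenever the word following site $k$ has at least $\lfloor i/30\rfloor$ holes in every prefix of length $i$.

Let $o(i)$ count the holes among the first $i$ letters of $\chi_2\cdots\chi_L$, and let $i\in\{0,\dots,L-1\}$ maximize $i-30\,o(i)$. Then $o(i)\le i/30$. If $i<L-1$, the site $k=i+2$ is empty and the word following it has the property just stated. Conditioning on $\zeta_2,\dots,\zeta_k$ gives

$$N^1\le K^{o(i)+1}\Big(\frac{1+1/K}2\Big)^{k-1}N^k\le K\gamma^{k-1}N^k,$$

because $K^{1/30}(1+1/K)/2<0.6$. If $i=L-1$, the same calculation gives $N^1\le\gamma^{L-1}$. This proves (9).

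**Step 5: conclusion.** Multiply (9) by $\sigma$, average, and use (8):

$$\frac{n_1}6\le K\sum_{k\ge2}\gamma^{k-1}\min\big\{5^{k-1}b_1,\;(3/2)^{k-1}n_1\big\}+\gamma^{L-1}.$$

Since $3\gamma/2<1$, the tail of the sum beyond a fixed index is at most $n_1/12$. Hence $n_1\le C(b_1+\gamma^L)$ with an absolute constant $C$. When $\alpha$ and $\beta$ are close enough to 1, we have $C(\frac12-\alpha q)\le\alpha-\frac12$, and (7) gives $J'\ge\frac14-O(\gamma^L)$.

Now average the shifts of $\pi_L$ over any macroscopic interval. By (K1), every limit is a mixture of Bernoulli measures. Its current is at least $1/4$, so it is $\nu_{1/2}$. ∎

#### The LD phase

From now on $\alpha$ is small and $\beta<1/2$. A lane with exit density $x$ offers the other lane the current $\beta G(x)$, where

$$G(x)=\lambda(1-x)+\alpha^2W,\qquad \lambda=\alpha(1-\alpha)/\beta .$$

By Lemma 2, $G'<0$ and $G(1-\beta)=\alpha+O(\alpha^2)$. So $G$ has a unique fixed point $x_*\in(0,1-\beta)$. It describes the symmetric LD state, and it attracts nearby points when $|G'(x_*)|<1$.

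### 2.4 Asymmetric Phases

Asymmetric states correspond to two-cycles of $\min(G,1-\beta)$. Put $Q(x)=G(G(x))-x$ for $x_*<x\le1-\beta$. If $\beta\ge2\alpha$, then $|G'|<1$ and $Q<0$. If $\beta\le\alpha/2$, then $|G'|>1$ and $Q>0$.

For $\alpha/2\le\beta\le2\alpha$, equation (5) gives

$$G'''=\alpha^2\big(\tfrac{21}8\beta+O(\alpha^2)\big)>0.\tag{10}$$

At a zero $x$ of $Q$, the mean of $G'$ over $[G(x),x]$ equals $-1$. Since $G'$ is strictly convex, the average of its two endpoint values exceeds $-1$. Both values are negative, so their product is less than one, that is, $Q'(x)<0$. Hence $Q$ has at most one zero, and there it changes from positive to negative.

If $|G'(x_*)|\neq1$, the sign of $Q$ near $x_*$ is that of $|G'(x_*)|-1$. Its sign at $1-\beta$ is that of $\bar s-1$, where $\bar s$ is the mean of $-G'$ over $[G(1-\beta),1-\beta]$. Both $|G'(x_*)|$ and $\bar s$ equal $\lambda+O(\alpha^2)$, and both have $\beta$-derivative $-\lambda/\beta+O(\alpha)<0$. So the equations $|G'(x_*)|=1$ and $\bar s=1$ have unique smooth solutions $\beta_+(\alpha)$ and $\beta_-(\alpha)$, each equal to $\alpha-\alpha^2+O(\alpha^3)$.

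Consider a two-cycle $m\pm d$ of $G$ with $\beta$ between these values, allowing $d=0$ at $\beta_+$. Then $\lambda=1+O(\alpha^2)$ and $m=\lambda(1-m)+O(\alpha^2)$, so $m=\frac12+O(\alpha^2)$. Apply the midpoint rule to the mean of $G'$, using (10):

$$\lambda=1+\alpha^2\,\partial_xW(\alpha,\alpha-\alpha^2,\tfrac12)+\tfrac7{16}\alpha^3d^2+O(\alpha^4).$$

Here $\partial_xW=\frac12+O(\alpha)$. It follows that $\beta_+-\beta=\frac7{16}\alpha^4d^2+O(\alpha^5)$. At $\beta_-$ we have $d=\frac12+O(\alpha)$, which proves (1). The same relation gives (2), with $2d$ equal to the difference of the currents divided by $\beta$.

Define $x_+$ in the three cases of Theorem 1 as follows.

- In case (a), $Q<0$ and we set $x_+=x_*$.
- In case (b), $x_+<1-\beta$ is the zero of $Q$.
- In case (c), $Q>0$ and we set $x_+=1-\beta$.

Put $u_*=\beta x_*$, $u_+=\beta x_+$ and $u_-=F(u_+)$. Let $\rho_\pm<1/2$ solve $j(\rho_\pm)=u_\pm$, except that $\rho_+=1-\beta$ in case (c). In that case $F(u_-)>j(\beta)$.

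With $\hat F=\min(F,j(\beta))$ and $\Phi=\hat F\circ\hat F$, we have shown that

$$\Phi^n(c)\to u_+\ \text{monotonically, for every }c\in(u_*,j(\beta)].\tag{11}$$

## 3. Thermodynamic Limit and Discussions

It remains to prove that the long system selects these states. In particular, we must exclude the unstable symmetric state and persistent oscillations.

### 3.1 Macroscopic Dynamics

We use standard facts about entropy solutions of $\partial_t\rho+\partial_yj(\rho)=0$ on $0<y<1$. They have boundary traces in $L^1_{\rm loc}$ [16]. Backward characteristics from points of continuity are straight lines of speed $1-2\rho$ on which $\rho$ is constant. For two solutions, Kruzhkov's inequality states that $w=(\rho-\tilde\rho)_+$ satisfies $\partial_tw+\partial_y\psi\le0$, where $\psi=\mathbf 1_{\rho>\tilde\rho}\,(j(\rho)-j(\tilde\rho))$ [17].

A *lane solution with demand* $v(t)\le1/4$ is an entropy solution whose traces satisfy, for almost every $t$,

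$$\rho(t,1)\in[0,\beta]\cup\{1-\beta\},\qquad j(\rho(t,0))\le v(t),\ \text{with equality if }\rho(t,0)<\tfrac12.\tag{12}$$

These are the boundary conditions of [18]; for ordinary reservoirs they were derived in [19]. The exit current is $u(t)=j(\rho(t,1))\le j(\beta)$. We call $t$ a *free time* if $u(t)<j(\beta)$. Put $\theta=1/(1-2\beta)$.

**Lemma 3.** Let $\rho$ and $\tilde\rho$ be lane solutions with $v\le\tilde v$ on $[t_0,t_1]$.

1. If $\rho\le\tilde\rho$ at time $t_0$, then $\rho\le\tilde\rho$ on $[t_0,t_1]$ and $u\le\tilde u$ on $[t_0,t_1+1)$.
2. If $t\in[t_0+\theta,t_1)$ is free for $\rho$, the same conclusions hold from time $t$ on, whatever the initial data.
3. The function $u(t)-t/2$ is nonincreasing for $t>\theta$. We take its right-continuous version.

*Proof.* Conditions (12) give $\psi\le0$ at the entrance and $\psi\ge0$ at the exit. Also $\psi\le w$, so information travels at speed at most one. Since $j$ is nondecreasing on the allowed exit traces, part 1 follows.

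For almost every free $t>\theta$, there are continuity points $(t,y_k)$ with $y_k\to1$ at which $\rho$ tends to $\rho(t,1)<\beta$. Their backward characteristics meet the entrance at times tending to

$$s=t-1/(1-2\rho(t,1))>t-\theta .$$

The flux of $w$ across such a line, from left to right, is $\psi-j'(\rho)w$, which is nonnegative by concavity. Hence $w=0$ in the triangle to the left of the line. This gives $\rho\le\tilde\rho$ at time $t$, and part 2 follows for almost every free time.

Apply the same argument to the fan $\tilde\rho(t',y)=\frac12(1-y/(t'-s))_+$, which is a lane solution with demand $1/4$ until time $s+\theta$. We obtain

$$u(t')\le\tfrac14\big(1-(t'-s)^{-2}\big)\qquad\text{for }t<t'<s+\theta .$$

The right side equals $u(t)$ at $t'=t$, has slope at most $1/2$, and reaches $j(\beta)$ at $s+\theta$. This proves part 3. Right-continuity then extends part 2 to all free times. ∎

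Comparison with constant solutions has three consequences, each valid for as long as the hypothesis on $v$ holds. In the first two, the bound on $u$ lasts one time unit longer.

- **(C1)** If $v\ge c$ with $c\le j(\beta)$, then $u\ge c$ after a delay $\theta$. For $c=j(\beta)$, take a limit from below.
- **(C2)** If $v\le c<j(\beta)$, then $u\le c$ after a delay $\theta+2/(j(\beta)-c)$. Indeed, the lane has mass at most one, so a free time must occur.
- **(C3)** If $v\ge c>j(\beta)$, then $\rho\equiv1-\beta$ after a bounded delay.

In (C1) and (C2) the density obeys the corresponding bound by the smaller root of $j(\rho)=c$. For (C3), compare with an initially empty lane of demand $c$ and an initially full lane of demand $1/4$. In the first, a shock runs from the exit to the entrance. In the second, a fan does so. Both leave density $1-\beta$ behind.

### 3.2 Hydrodynamic Limit

We allow different small entrance rates in the two lanes, with junction currents $F_1$ and $F_2$.

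**Proposition 4.** Every initial pair of profiles determines a unique pair of lane solutions with $v_1=F_1(u_2)$ and $v_2=F_2(u_1)$. On bounded time intervals their heights depend continuously on the initial data. For all $T$ and $\varepsilon$, it is overwhelming, uniformly in the initial configuration, that the rescaled heights $h(tL,yL)/L$ stay within $\varepsilon$ of those of the solution for $t\le T$.

*Proof.* Uniqueness follows from Lemma 3(1), applied in time steps of length one.

Take initial configurations converging to given profiles, and any events of probability $e^{-o(L)}$ along a sequence of sizes. Below we use countably many overwhelming events, by restricting auxiliary densities and times to rational values. Choose an outcome in each given event so that every one of these overwhelming events holds for all large $L$. Poisson bounds give a subsequence on which the rescaled heights converge to Lipschitz functions.

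We will show that every such limit solves the coupled problem. This gives existence, and convergence with overwhelming probability. A diagonal choice of $L$ then gives continuity in the initial data, and compactness gives uniformity.

*The bulk.* The height of a lane on $\mathbb Z$ is the minimum of heights started from steps [20]. A step height differs from its limit shape by more than $\varepsilon t$ with probability at most $Ce^{-ct}$ [20, 21]. Together with the finite speed of propagation, this gives the Hopf–Lax formula locally for the limiting heights. So the limiting densities are entropy solutions.

Fix a junction. By the trace theorem, for almost every $t$ there are scales $\delta\to0$ on which both limiting heights are linear up to $o(\delta)$, in boxes of size $O(\delta)$ at the junction. Let $\rho_A$ and $\rho_B$ be the exit and entrance traces.

*Local order.* We use a multi-class coupling of the type in [22]. Let $r<r'<\min(\rho_A,\beta)$. At time $(t-\delta)L$, start reference lanes $\xi\le\xi'$ of these densities, ending at the exit of the true lane $\eta$. Call a site *bad* if $(\eta,\xi,\xi')=(0,1,1)$ there.

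The exit clocks of the references contain that of $\eta$, so no bad site is created at the exit. A bulk clock replaces the contents of two sites by their coordinatewise minimum and maximum, and this creates none either. A bad site moves forward only past $(0,0,0)$ or $(0,0,1)$, and backward only past $(1,1,1)$. Thus, on the bond behind it, $h^\eta-h^\xi$ is constant and $h^{\xi'}-h^\xi$ is nonincreasing.

Suppose a bad site lies within $\delta L$ of the exit at some time in $I=[tL,(t+\delta)L]$. It has existed for a time $sL$ with $\delta\le s\le2\delta$, inside a box of size $O(\delta L)$. By (K2), constancy of $h^\eta-h^\xi$ forces its displacement to be $L[(1-\rho_A-r)s+o(\delta)]$. Then $h^{\xi'}-h^\xi$ has changed by

$$L\big[(r'-r)(\rho_A-r')s+o(\delta)\big]>0,$$

which is impossible. For small $\delta$, therefore, $\eta\ge\xi$ near the exit throughout $I$.

If $\rho_B<1/2$, exchange particles and holes in this argument. It shows that lane B is dominated near its entrance by a reference lane of density $r$, for any $r$ with $\max(\alpha,\rho_B)<r<1/2$.

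*Local statistics.* Average the configuration near the junction over $I$, and let $L\to\infty$ along a subsequence. The martingales of local functions have exponential tail bounds. Hence the limit is stationary for the junction, and its currents equal the macroscopic currents averaged over $I$.

For a reference lane, the same reasoning also applies to the time-reversed path. The limit is therefore stationary for the sum of the forward and reversed generators. This sum is symmetric exclusion on a half-line with a reservoir of density $r$. Its only stationary law is $\nu_r$, since its dual walks are absorbed almost surely.

Letting $\delta\to0$ gives a stationary junction state with currents $j(\rho_A)$ and $j(\rho_B)$. Its A-marginal dominates $\nu_r$ for every $r<\min(\rho_A,\beta)$. By (K3), this marginal lies between $\mu_u$ and $\nu_{1-\beta}$, where $u=j(\min(\rho_A,\beta))$.

If $\rho_A>\beta$, this forces $j(\rho_A)=j(\beta)$, so $\rho_A=1-\beta$. In all cases the A-marginal and $\mu_u$ are ordered and have equal exit densities. Under the monotone coupling their gate processes therefore coincide. Property (J) now gives the entrance condition in (12) with $v=F(u)$. ∎

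### 3.3 Stationary State: Proof of Theorem 1

**Step 1: upper bound.** Start from $u_a\le j(\beta)$ and apply (C1) and (C2) alternately. After a time depending only on $n$, both exit currents are at most $\Phi^n(j(\beta))$. By (11), these bounds tend to $u_+$.

In case (a), both demands consequently tend to $u_*$, and all solutions converge uniformly to the symmetric state. Proposition 4 and stationarity prove (a). Assume from now on that we are in case (b) or (c).

**Step 2: capture and lifetime.** Put $T_*=2\theta+2/(j(\beta)-u_*)+1$. Suppose $u_a\ge c>u_*$ on an interval of length at least $T_*$; we may assume $c\le u_+$.

By (C2), the other lane has exit current at most $F(c)$. By (C1), we then have $u_a\ge\Phi(c)\ge c$ on an interval that overlaps the original one and ends later by at least one time unit. The bound therefore persists forever, and it improves to $\Phi^n(c)$ after a time $nT_*$. By (11), Step 1 and (C1)–(C3), the solution converges to the flat state in which lane $a$ has density $\rho_+$. The convergence is uniform for fixed $c$. We call such a solution *captured*.

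By Lemma 3(3), closeness of the integrated exit current to $u_+t$ implies closeness of the current itself to $u_+$. Continuity in the initial data thus shows that all solutions starting near either flat state are captured there, with $c=(u_*+u_+)/2$.

Given $\varepsilon$, we can therefore find $\varepsilon'<\varepsilon$ and $T_0$ with the following property. A solution starting within $\varepsilon'$ of a flat state stays within $\varepsilon/2$ of it, and is within $\varepsilon'/2$ at time $T_0$. Let $U_\pm$ be the two $\varepsilon'$-neighborhoods. By Proposition 4, the particle system started in $U_\pm$ stays $\varepsilon$-close and is back in $U_\pm$ at time $T_0L$, except with probability $e^{-c_0L}$. Iteration gives the exponential lifetime.

**Step 3: capture by a weak field.** Small noise is known to select stable equilibria in finite-dimensional monotone systems [23]. Here we give a direct argument.

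Lower the entrance rate of lane 2 by a small $\omega$ during the macroscopic time $[0,T]$, where $T=C/\omega$ and $C$ is a large constant. By (4), this lowers $F_2$ by at least $\kappa\omega$, for some $\kappa>0$. Let $\Lambda$ be a Lipschitz constant of $F$, and put

$$\delta=\frac{\kappa\omega}{2\Lambda},\qquad c_\omega=\hat F(u_*-\delta)>u_*,\qquad T_1=T_*+\theta .$$

If the unperturbed solution has $u_a\ge c_\omega$ on an interval of length $T_*$ in $[0,2T]$, for either lane, it is captured without the field. Suppose it has no such interval. Then, within $[0,2T]$:

- every interval of length $T_*$ contains a free time for each lane;
- every interval of length $T_1$ contains a time with $u_1>u_*-\delta$, by (C1).

Denote the perturbed solution by a superscript $\omega$. Lemma 3(1) gives $u_1^\omega\ge u_1$ and $u_2^\omega\le u_2$. In particular, free times of lane 2 remain free. We claim that, as long as $4n\delta\le T$,

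$$u_1^\omega(t)\ge u_1(t+s)\qquad\text{for }0\le s\le4n\delta,\quad \theta+2nT_1<t\le T.\tag{13}$$

This holds for $n=0$. If it holds for $n$, Lemma 3(3) gives $u_1(t+s)\le u_1^\omega(t)+2\delta$ for $s\le4(n+1)\delta$. Hence

$$v_2^\omega(t)\le F(u_1^\omega(t))-\kappa\omega\le F(u_1(t+s))=v_2(t+s).$$

After a delay $T_1$, Lemma 3(2) gives $u_2^\omega(t)\le u_2(t+s)$, and so $v_1^\omega(t)\ge v_1(t+s)$. A second application of Lemma 3(2) gives (13) for $n+1$.

Take $n=\lceil T_1/(4\delta)\rceil$. Then $u_1^\omega>u_*-\delta$ after a time $O(1/\omega)$, and therefore $v_2^\omega\le u_*-\kappa\omega/2$. For $C$ large, (C2) and (C1) give

$$u_1^\omega\ge\hat F(u_*-\kappa\omega/2)>u_*\qquad\text{on }[T-T_*,T].$$

The field only lowers $v_2$, so Step 2 still applies. The solution is captured after the field is switched off.

**Step 4: the stationary law.** By Step 3 and Proposition 4, there is a multiple $T'$ of $T_0$ with the following property. From any configuration, either the perturbed or the unperturbed particle system lies in $U=U_+\cup U_-$ at time $T'L$ with probability at least $1/2$, for large $L$.

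Changing one Poisson rate by $\omega$ for a time $CL/\omega$ costs relative entropy $O(\omega L)$. By the entropy inequality, the original system is in $U$ at time $T'L$ with probability at least $e^{-C'\omega L}$, where $C'$ does not depend on $\omega$. The stationary flows into and out of $U$ are equal, so

$$\pi_L(U^c)\,e^{-C'\omega L}\le(T'/T_0)\,e^{-c_0L}.$$

Choose $\omega<c_0/(2C')$. Then $\pi_L(U^c)$ is exponentially small. Symmetry gives the two states equal weights. ∎

### 3.4 Comparison with Earlier Results

At small $\alpha$, the mean-field LD/LD interval of [7] runs from $\alpha-\alpha^2+O(\alpha^4)$ to $\alpha-\alpha^2+\alpha^3/4+O(\alpha^4)$. By (1), the true interval lies entirely below it and is narrower by a factor of order $\alpha$.

The two intervals also have different origins. The mean-field interval comes from a term $-\alpha(1-x)^2$ in $G$. That term is absent from the exact map, because the gate stays open or closed for long periods. The exact interval comes from the cubic term $\frac7{16}\alpha^2\beta x^3$. Part of this term is the contribution of two particles waiting behind an empty exit site.

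Tian et al. [8] also located candidate states by intersecting two junction curves, computed in cluster approximations. They rejected the LD/LD solution because an HD/LD candidate carries less current. For the exact map, that candidate is not self-consistent when $\beta_-<\beta<\beta_+$. There $F(F(j(\beta)))<j(\beta)$, so the dense lane receives too few particles and drains.

Our results do not contradict the simulation data of [7], whose size analysis was done at $\alpha=0.9$. They show that the absence of the LD/LD phase cannot hold throughout the parameter space.

## 4. Summary and Conclusions

We have proved that the two-channel ASEP with narrow entrances has all four predicted phases in the thermodynamic limit. For small entrance rates and $\beta<1/2$, the stationary state is determined by the two-cycles of an exact junction map. Symmetry is broken in two stages, and the intermediate LD/LD phase has width $7\alpha^4/64+O(\alpha^5)$. For rates near one, the gates cannot reduce the current below $1/4$.

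We have not computed $\alpha_0$ or $\varepsilon_0$, and we have not treated the transition lines themselves. It remains open whether the LD/LD interval closes at larger $\alpha$, and where the boundary of the MC phase lies.
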